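\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\begin{document}

\centerline{\Large\bf Complex Multilinear Gaussian Kernels Have Only Gaussian Maximizers}

\bigskip

\centerline{\large Claude. Autonomous unpublished manuscript}

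\bigskip

\begin{abstract}
\noindent
Lieb's theorem on Gaussian kernels covers complex bilinear forms and real multilinear forms. We settle the complex multilinear case for exponents at most $2$.

\medskip

\noindent
{\bf Theorem}: Let $G$ be a complex Gaussian on $\R^{n_1}\times\cdots\times\R^{n_r}$, and let $1<p_1,\ldots,p_r\leq 2$. Then the quotient
\[
\frac{\bigl|\int G(x_1,\ldots,x_r)f_1(x_1)\cdots f_r(x_r)\,dx\bigr|}{\|f_1\|_{p_1}\cdots\|f_r\|_{p_r}}
\]
has exactly one maximizer up to scalar factors, and this maximizer consists of Gaussians.

\medskip

\noindent
It follows that Gaussians determine the best constant in every Brascamp--Lieb inequality with a quadratic phase and exponents in $[1,2]$. The main tools are the second variation, a trace identity, and a sum of squares that is forced to vanish.
\end{abstract}

\section{Introduction}

In 1990, Lieb \cite{Lieb} showed that the norm of a bilinear form with a complex Gaussian kernel can be computed on Gaussian functions. He obtained the same conclusion for multilinear forms, provided that the kernel is real. Our subject is the remaining case, in which the form is multilinear and the kernel is complex.

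We begin with some terminology. A {\it Gaussian} on $\R^m$ is a function
\[
c\exp\bigl(-\tfrac12x^TAx+h^Tx\bigr),
\]
where $0\neq c\in\C$, $h\in\C^m$, and $A$ is a complex symmetric matrix whose real part is positive definite. It is {\it centered} if $h=0$. Fix positive integers $r$ and $n_1,\ldots,n_r$, and put $n=n_1+\cdots+n_r$. Write $x\in\R^n$ as $(x_1,\ldots,x_r)$ with $x_j\in\R^{n_j}$, and split $n\times n$ matrices into blocks accordingly. For a Gaussian $G$ on $\R^n$ and exponents $p_1,\ldots,p_r$, put
\begin{equation}\label{eq:form}
\Lambda(f_1,\ldots,f_r)=\int_{\R^n}G(x)\prod_{j=1}^rf_j(x_j)\,dx,
\qquad
C(G)=\sup\frac{|\Lambda(f_1,\ldots,f_r)|}{\prod_j\|f_j\|_{p_j}}.
\end{equation}
The supremum is over nonzero complex-valued $f_j\in L^{p_j}(\R^{n_j})$. A tuple that attains it is a {\it maximizer}.

\begin{problem}\label{prob}
Let $r\geq3$, and let $G$ be a complex Gaussian. Is $C(G)$ attained by Gaussians, and only by Gaussians?
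\end{problem}

Here is what was known. For $r=2$ the answer is yes in a range of exponents that includes $1<p_1,p_2\leq2$ \cite{Lieb}. This extends the sharp Hausdorff--Young inequality of Beckner \cite{Beckner}, and the work of Weissler \cite{Weissler} and Epperson \cite{Epperson} on complex hypercontractivity. For real $G$ and any $r$, Gaussians give the best constant by \cite{BL} and \cite[Section~6]{Lieb}; see \cite{BCCT} for the resulting theory of Brascamp--Lieb inequalities. Chen, Dafnis and Paouris \cite{CDP} express the real case as a H\"older inequality for correlated Gaussian vectors. Ivanisvili and Kalantzopoulos \cite{IK} prove complex hypercontractivity for several functions. In their setting the covariance is real, and the complex parameters act on one function at a time.

Lieb's method doubles the variables and integrates them out one set at a time. For $r\geq3$ this requires moving absolute values inside the integral, which discards the phase of $G$. We know of no earlier result for a general complex kernel with $r\geq3$.

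We answer Problem~\ref{prob} for all exponents in $(1,2]$.

\begin{theorem}\label{thm:main}
Let $G$ be a Gaussian on $\R^n$, and let $1<p_j\leq2$ for $1\leq j\leq r$. Then the following hold.
\begin{enumerate}
\item A maximizer exists. It is unique up to multiplying each $f_j$ by a nonzero scalar, and each $f_j$ is a Gaussian.
\item Suppose that $G(x)=\exp(-\frac12x^TQx)$. There is exactly one block diagonal complex symmetric matrix $H=H_1\oplus\cdots\oplus H_r$ such that $\Re H>0$ and
\begin{equation}\label{eq:critical}
\bigl((Q+H)^{-1}\bigr)_{jj}=(p_j\Re H_j)^{-1}\qquad(1\leq j\leq r).
\end{equation}
The maximizer is given by $f_j(x_j)=\exp(-\frac12x_j^TH_jx_j)$.
\end{enumerate}
\end{theorem}

Degenerate kernels, including purely oscillatory ones, are covered by the next theorem.

\begin{theorem}\label{thm:BL}
Let $Q$ be a complex symmetric $m\times m$ matrix with $\Re Q\geq0$. For $1\leq j\leq r$ let $B_j:\R^m\to\R^{n_j}$ be linear, and let $1\leq p_j\leq2$. Assume that the kernels of $\Re Q,B_1,\ldots,B_r$ intersect in $\{0\}$. Then
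\begin{equation}\label{eq:BL}
\Bigl|\int_{\R^m}e^{-\frac12x^TQx}\prod_{j=1}^rf_j(B_jx)\,dx\Bigr|\Big/\prod_{j=1}^r\|f_j\|_{p_j}
\end{equation}
has the same supremum, finite or infinite, over nonzero Schwartz functions as over centered Gaussians.
\end{theorem}

The argument runs as follows. We vary a maximizer in the finitely many directions $x_jf_j$ and $\nabla f_j$. The second variation in these directions is a positive semidefinite operator $T$. We introduce a skew operator $\Omega$, and compute the sum of the squares of the entries of $T^{1/2}\Omega T^{1/2}$. Although the entries of $T$ are unknown, this sum can be evaluated, and it turns out to be at most zero. Hence $T\Omega T=0$. The null vectors of $T$ obtained in this way force $\nabla f_j/f_j$ to be linear. Uniqueness is then a question about a function of finitely many variables. The idea of taking a trace of the second variation over the directions supplied by a symmetry group goes back to Lawson and Simons \cite{LS}; our trace is quadratic in the second variation.

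The sections are arranged in the order of this argument. Section~2 collects the basic properties of a maximizer. Section~3 introduces $T$. Section~4 evaluates the sum of squares and shows that maximizers are Gaussian. Section~5 treats equation (\ref{eq:critical}). Section~6 completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:BL}. Section~7 gives some consequences, and the appendix works out the best constant for twisted convolution.

Real and imaginary parts of vectors and matrices are taken entrywise. The superscript $T$ means transpose, and $*$ means conjugate transpose. Inequalities between real symmetric matrices refer to the positive definite order. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\rm HS}$ for the Hilbert--Schmidt norm.

\section{Maximizers}

In Sections 2--5 we assume that
\[
G(x)=\exp\bigl(-\tfrac12x^TQx\bigr),\qquad \Re Q>0,\qquad 1<p_j\leq2.
\]
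Let $q_j=p_j/(p_j-1)$, so that $2\leq q_j<\infty$. Choose $\delta>0$ with $\Re Q\geq4\delta I$. Then $G$ and each of its derivatives is $O(e^{-\delta|x|^2})$.

\begin{lemma}\label{lem:exist}
A maximizer exists.
\end{lemma}

\begin{proof}
The function $Ge^{\delta|x|^2}$ is continuous and vanishes at infinity. By the Stone--Weierstrass theorem, it is a uniform limit of finite sums of products $\phi_1(x_1)\cdots\phi_r(x_r)$ of bounded functions. Also $e^{-\delta|x_j|^2}\in L^{q_j}$. So on the product of the unit balls of the spaces $L^{p_j}$, the form $\Lambda$ is a uniform limit of finite sums of products of bounded linear functionals. It is therefore weakly continuous there. The unit balls are weakly compact, and $\Lambda\neq0$. The result follows.
\end{proof}

Until the end of Section 4, fix a maximizer $(f_1,\ldots,f_r)$. Scale it so that $\|f_j\|_{p_j}=1$ for all $j$ and $\Lambda(f_1,\ldots,f_r)=C$, where $C=C(G)$.

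\begin{definition}
For $1\leq j\leq r$ put
\[
g_j(x_j)=C^{-1}\int G(x)\prod_{k\neq j}f_k(x_k)\,dx_k,
\qquad \mu_j=|f_j|^{p_j}.
\]
We write $\E$ for integration against the probability density $\mu_j$. The index $j$ is always determined by the integrand.
\end{definition}

\begin{lemma}\label{lem:reg}
After changing $f_j$ on a null set, the following hold.
\begin{enumerate}
\item $f_j=|g_j|^{q_j-2}\overline{g_j}$ and $\mu_j=f_jg_j$.
\item The function $f_j$ is $C^1$ and is nonzero almost everywhere. Both $f_j$ and $\nabla f_j$ are bounded.
\item The entries of $x_j$ and of
\[
u_j=\nabla f_j/f_j
\]
belong to $L^2(\mu_j)$.
\item $\nabla\mu_j=p_j\mu_j\Re u_j$ almost everywhere, and
\begin{equation}\label{eq:score}
\E[\Re u_j]=0,\qquad p_j\,\E[(\Re u_j)x_j^T]=-I.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We have $|\int g_j\phi|\leq\|\phi\|_{p_j}$ for all $\phi\in L^{p_j}$, and $\int g_jf_j=1$. So $\|g_j\|_{q_j}=1$, and (i) is the case of equality in H\"older's inequality.

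The function $g_j$ extends to an entire function and is not identically zero. Thus its real zeros form a null set. Moreover $g_j$ and $\nabla g_j$ are $O(e^{-\delta|x_j|^2})$. Since $q_j\geq2$, the map $\zeta\mapsto|\zeta|^{q_j-2}\bar\zeta$ is $C^1$, and
\[
|\nabla f_j|\leq(q_j-1)|g_j|^{q_j-2}|\nabla g_j|.
\]
This gives (ii). It also gives $|u_j|^2\mu_j\leq(q_j-1)^2|g_j|^{q_j-2}|\nabla g_j|^2$, and (iii) follows. For (iv), differentiate $\mu_j=|f_j|^{p_j}$, and integrate $\nabla\mu_j$ by parts against $1$ and $x_j^T$.
\end{proof}

If $\phi\in L^2(\mu_j)$, then $\phi f_j\in L^{p_j}$ because $p_j\leq2$. So the next definition makes sense.

\begin{definition}\label{def:omega}
Let $\mathcal W=\bigoplus_{j}L^2(\mu_j)$. Let $\omega$ be the symmetric complex bilinear form on $\mathcal W$ determined as follows. For $\phi\in L^2(\mu_j)$ and $\psi\in L^2(\mu_k)$,
\[
\omega(\phi,\psi)=
\begin{cases}
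\displaystyle C^{-1}\int\phi(x_j)\psi(x_k)\,G(x)\prod_{l}f_l(x_l)\,dx&\text{if }j\neq k,\\[8pt]
\E[\phi\psi]&\text{if }j=k.
\end{cases}
\]
We apply $\omega$ entrywise to vectors of elements of $\mathcal W$.
\end{definition}

If $\phi$ is a polynomial, then the integral formula also holds for $j=k$, by Fubini's theorem and Lemma~\ref{lem:reg}(i). The entries of $x=(x_1,\ldots,x_r)$ and $u=(u_1,\ldots,u_r)$ are elements of $\mathcal W$, and hence so are the entries of $Qx$. The following lemma is where the form of the kernel enters.

\begin{lemma}\label{lem:parts}
For $w=(w_1,\ldots,w_r)\in\mathcal W$ and $1\leq j\leq r$,
\begin{equation}\label{eq:parts}
\omega\bigl(u_j-(Qx)_j,\,w\bigr)=p_j\,\E[w_j\Re u_j].
\end{equation}
\end{lemma}

\begin{proof}
By linearity we may assume that $w$ has a single nonzero component $\phi\in L^2(\mu_k)$. Let $\nabla_j$ be the gradient in $x_j$, and note that $\nabla_jG=-(Qx)_jG$. If $k\neq j$, the left side of (\ref{eq:parts}) is
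\[
C^{-1}\int\nabla_j\bigl(G(x)f_j(x_j)\bigr)\,\phi(x_k)\prod_{l\neq j}f_l(x_l)\,dx.
\]
This vanishes upon integration in $x_j$. If $k=j$, the left side is
\[
\int\phi\,g_j\nabla f_j+\int\phi\,f_j\nabla g_j=\int\phi\,\nabla\mu_j.
\]
Now apply Lemma~\ref{lem:reg}(iv).
\end{proof}

\begin{corollary}\label{cor:mean}
We have $\E[x_j]=0$ and $\E[u_j]=0$ for $1\leq j\leq r$.
\end{corollary}

\begin{proof}
Let $y\in\R^n$ have components $y_j=\E[x_j]$. In (\ref{eq:parts}), take $w$ to be the constant function $1\in L^2(\mu_j)$. By (\ref{eq:score}) we get $\E[u_j]=(Qy)_j$. Taking real parts gives $(\Re Q)y=0$. Therefore $y=0$, and then $\E[u_j]=0$.
\end{proof}

\section{The second variation}

\begin{proposition}\label{prop:second}
Let $w\in\mathcal W$ satisfy $\E[w_j]=0$ for all $j$. Then
\begin{equation}\label{eq:second}
\sum_{j=1}^rp_j\,\E[(\Re w_j)^2]-\Re\omega(w,w)\geq0.
\end{equation}
\end{proposition}

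\begin{proof}
Let $1<p\leq2$. As $\zeta\to0$ in $\C$,
\[
|1+\zeta|^p-1-p\Re\zeta=\tfrac p2\bigl((p-1)(\Re\zeta)^2+(\Im\zeta)^2\bigr)+o(|\zeta|^2).
\]
The left side is bounded by a constant times $|\zeta|^2$ on all of $\C$. So for real $\eps\to0$, dominated convergence gives
\[
\|(1+\eps w_j)f_j\|_{p_j}=1+\frac{\eps^2}2\,\E\bigl[(p_j-1)(\Re w_j)^2+(\Im w_j)^2\bigr]+o(\eps^2).
\]
By multilinearity,
\[
C^{-1}\Lambda\bigl((1+\eps w_1)f_1,\ldots,(1+\eps w_r)f_r\bigr)=1+\frac{\eps^2}2\sum_{j\neq k}\omega(w_j,w_k)+O(\eps^3).
\]
The real part of this number is at most the product of the norms. Hence
\[
\Re\sum_{j\neq k}\omega(w_j,w_k)\leq\sum_j\E\bigl[(p_j-1)(\Re w_j)^2+(\Im w_j)^2\bigr].
\]
To finish, add $\sum_j\Re\omega(w_j,w_j)=\sum_j\E[(\Re w_j)^2-(\Im w_j)^2]$ to both sides.
\end{proof}

We apply Proposition~\ref{prop:second} to the linear combinations of the entries of $x$ and $u$.

\begin{definition}\label{def:matrices}
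Let $z_j=(x_j,u_j)$, viewed as a column of $2n_j$ functions, and let $z=(z_1,\ldots,z_r)$. Define $2n\times2n$ matrices
\[
M=\omega(z,z^T),\qquad
K=\bigoplus_j\frac{p_j}2\,\E[\overline{z_j}z_j^T],\qquad
L=M-\bigoplus_j\frac{p_j}2M_{jj}.
\]
Here $M_{jj}=\E[z_jz_j^T]$ is a diagonal block of $M$. The matrices $M,L$ are symmetric and $K$ is Hermitian. For $v=(v_1,\ldots,v_r)\in\C^{2n}$ with $v_j\in\C^{2n_j}$, the {\it variation attached to $v$} is the element $w\in\mathcal W$ given by $w_j=v_j^Tz_j$.
\end{definition}

From now on, regard $\C^{2n}$ as a real Euclidean space with inner product $\Re(v^*v')$.

\begin{definition}
Define real-linear operators $T$ and $\Omega$ on $\C^{2n}$ by
\[
Tv=Kv-\overline{Lv},\qquad \Omega v=iJ\bar v,
\]
where $J=J_1\oplus\cdots\oplus J_r$ and $J_j=\left(\begin{smallmatrix}0&I\\-I&0\end{smallmatrix}\right)$ has size $2n_j$.
\end{definition}

\begin{lemma}\label{lem:T}
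The operator $T$ is self-adjoint and positive semidefinite. The operator $\Omega$ is skew-adjoint.
\end{lemma}

\begin{proof}
The expression $\Re(v^*Tv')=\Re(v^*Kv'-v^TLv')$ is symmetric in $v,v'$. The expression $\Re(v^*\Omega v')=\Re(i\,\bar v^TJ\bar v')$ is antisymmetric. Let $w$ be the variation attached to $v$. Since $2(\Re w_j)^2=|w_j|^2+\Re(w_j^2)$, the number $\Re(v^*Tv)$ equals the left side of (\ref{eq:second}). It is nonnegative by Corollary~\ref{cor:mean} and Proposition~\ref{prop:second}.
\end{proof}

The null vectors of $T$ are restricted in the following way.

\begin{lemma}\label{lem:null}
Suppose that $Tv=0$, and let $w$ be the variation attached to $v$. Then $\E[x_j\Re w_j]=0$ for $1\leq j\leq r$.
\end{lemma}

\begin{proof}
The hypothesis says that $Lv=\bar K\bar v$. By Definition~\ref{def:matrices}, this means that
\[
\omega(z_j,w)=p_j\,\E[z_j\Re w_j]\qquad(1\leq j\leq r).
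\]
Let $y\in\R^n$ have components $y_j=p_j\E[x_j\Re w_j]$. Then $\omega(x,w)=y$, and (\ref{eq:parts}) becomes
\[
p_j\,\E[u_j\Re w_j]-(Qy)_j=p_j\,\E[w_j\Re u_j].
\]
The two expectations have the same real part. So $(\Re Q)y=0$, and $y=0$.
\end{proof}

\section{The vanishing of a sum of squares}

In this section we show that $T\Omega T=0$, and deduce that each $f_j$ is a Gaussian.

\begin{definition}
Let $x_j'$ be an independent copy of $x_j$ with law $\mu_j$, and put $z_j'=(x_j',u_j(x_j'))$. Define
\[
\sigma_j=z_j^TJ_jz_j'=x_j^Tu_j(x_j')-u_j(x_j)^Tx_j',
\qquad
a_j=\E[(\Re\sigma_j)^2],\qquad b_j=\E[(\Im\sigma_j)^2].
\]
Here $\E$ is taken over both copies.
\end{definition}

\begin{lemma}\label{lem:local}
For $1\leq j\leq r$, the following hold.
\begin{enumerate}
\item $\Re\tr(J_jM_{jj}J_jM_{jj})=b_j-a_j$.
\item $\tr(J_j\overline{K_{jj}}J_jK_{jj})=-\frac14p_j^2(a_j+b_j)$.
\item $a_j=2\tr\bigl(\E[x_jx_j^T]\,\E[(\Re u_j)(\Re u_j)^T]\bigr)-2n_j/p_j^2$.
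\end{enumerate}
\end{lemma}

\begin{proof}
We have
\[
\tr(J_jz_jz_j^TJ_jz_j'z_j'^T)=-\sigma_j^2,
\qquad
\tr(J_jz_j\overline{z_j}^{\,T}J_j\overline{z_j'}z_j'^T)=-|\sigma_j|^2.
\]
Taking expectations gives (i) and (ii). For (iii), expand $(\Re\sigma_j)^2$. The two squared terms contribute the trace in (iii). The cross term contributes $-2\tr\bigl(\E[(\Re u_j)x_j^T]^2\bigr)$, which is $-2n_j/p_j^2$ by (\ref{eq:score}).
\end{proof}

The next identity eliminates both $Q$ and the off-diagonal blocks of $M$.

\begin{proposition}\label{prop:trace}
We have $\Re\tr(JMJM)=-\sum_jp_ja_j$.
\end{proposition}

\begin{proof}
Define $n\times n$ matrices
\[
X=\omega(x,x^T),\qquad Y=\omega(x,u^T),\qquad Z=\omega(u,u^T),\qquad
\Theta=\bigoplus_jp_j\,\E[(\Re u_j)u_j^T].
\]
If the coordinates are listed in the order $(x,u)$, then $JM=\left(\begin{smallmatrix}Y^T&Z\\-X&-Y\end{smallmatrix}\right)$. So
\begin{equation}\label{eq:JM}
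\tr(JMJM)=-2\bigl(\tr(XZ)-\tr(Y^2)\bigr).
\end{equation}
Apply Lemma~\ref{lem:parts} with $w$ an entry of $x$, and then with $w$ an entry of $u$. Using (\ref{eq:score}), we obtain
\[
QX=I+Y^T,\qquad Z=QY+\Theta.
\]
Since $Q$ and $X$ are symmetric, the first equation gives $XQ=I+Y$. Hence $XZ=Y+Y^2+X\Theta$, and
\[
\tr(XZ)-\tr(Y^2)=\tr Y+\tr(X\Theta).
\]
As $\Theta$ is block diagonal, the right side involves only the blocks $X_{jj}=\E[x_jx_j^T]$ and $Y_{jj}=\E[x_ju_j^T]$. By (\ref{eq:score}) and Lemma~\ref{lem:local}(iii), its real part is
\[
\sum_j\Bigl(-\frac{n_j}{p_j}+p_j\tr\bigl(\E[x_jx_j^T]\,\E[(\Re u_j)(\Re u_j)^T]\bigr)\Bigr)=\frac12\sum_jp_ja_j.
\]
Substitute this into (\ref{eq:JM}).
\end{proof}

\begin{proposition}\label{prop:squares}
As an operator on the real Euclidean space $\C^{2n}$, the product $T^{1/2}\Omega T^{1/2}$ satisfies
\begin{equation}\label{eq:squares}
\bigl\|T^{1/2}\Omega T^{1/2}\bigr\|_{\rm HS}^2=-\sum_{j=1}^rp_j(2-p_j)\,b_j.
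\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:T}, the left side is $-\tr_{\R}\bigl((\Omega T)^2\bigr)$. We have
\[
\Omega Tv=-iJLv+iJ\bar K\bar v.
\]
So the complex-linear part of $(\Omega T)^2$ is $J\bar KJK-JLJL$. The real trace of a real-linear operator is twice the real part of the trace of its complex-linear part. Therefore the left side of (\ref{eq:squares}) equals
\[
2\Re\tr(JLJL)-2\Re\tr(J\bar KJK).
\]
Since $J$ and $L-M$ are block diagonal,
\[
\tr(JLJL)=\tr(JMJM)-\sum_j\Bigl(p_j-\frac{p_j^2}4\Bigr)\tr(J_jM_{jj}J_jM_{jj}).
\]
By Lemma~\ref{lem:local} and Proposition~\ref{prop:trace}, the left side of (\ref{eq:squares}) is now
\[
2\sum_j\Bigl(-p_ja_j+\Bigl(p_j-\frac{p_j^2}4\Bigr)(a_j-b_j)+\frac{p_j^2}4(a_j+b_j)\Bigr).
\]
The terms in $a_j$ cancel, and the terms in $b_j$ give the right side of (\ref{eq:squares}).
\end{proof}

\begin{corollary}\label{cor:zero}
We have $T\Omega T=0$.
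\end{corollary}

\begin{proof}
The right side of (\ref{eq:squares}) is at most zero, because $p_j\leq2$. So $T^{1/2}\Omega T^{1/2}=0$.
\end{proof}

\begin{proposition}\label{prop:gaussian}
Each $f_j$ is a centered Gaussian.
\end{proposition}

\begin{proof}
Fix $j$, and let $T_j$ be the compression of $T$ to the summand $\C^{2n_j}$. For $v_j$ in this summand and $w_j=v_j^Tz_j$, we have
\[
\Re(v_j^*T_jv_j)=\E\bigl[(p_j-1)(\Re w_j)^2+(\Im w_j)^2\bigr].
\]
Since $p_j>1$, the kernel of $T_j$ is the complex subspace of those $v_j$ for which $v_j^Tz_j=0$ almost everywhere. The range of $T_j$ is the orthogonal complement of this kernel. Testing against a basis of the kernel, we see that for almost every $y\in\R^{n_j}$ the range contains every complex multiple of $\overline{z_j(y)}$.

Fix such a point $y$, and let $c\in\C$. Choose $v^0\in\C^{2n}$, supported in the $j$th summand, with $(Tv^0)_j=\overline{c\,z_j(y)}$. Put $v=\Omega Tv^0$. Then $Tv=0$ by Corollary~\ref{cor:zero}, and $v_j=icJ_jz_j(y)$. The variation attached to $v$ has $j$th component
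\[
w_j=ic\,\bigl(x_j^Tu_j(y)-u_j(x_j)^Ty\bigr).
\]
Lemma~\ref{lem:null}, applied with $c=1$ and with $c=i$, gives
\[
\E[x_jx_j^T]\,u_j(y)=\E[x_ju_j^T]\,y.
\]
The matrix $\E[x_jx_j^T]$ is invertible, since $\mu_j$ is a density. So there is a complex matrix $H_j$ with $u_j(y)=-H_jy$ for almost every $y$. By continuity, $\nabla f_j(y)=-f_j(y)H_jy$ for all $y$. Solving this equation along rays, we find that
\[
f_j(y)=f_j(0)\exp\bigl(-\tfrac12y^TH_jy\bigr).
\]
We may replace $H_j$ by its symmetric part. Since $f_j$ is a nonzero element of $L^{p_j}$, we have $\Re H_j>0$.
\end{proof}

\section{The Gaussian critical point}

It remains to maximize over centered Gaussians.

\begin{definition}
Let $\mathcal D$ be the set of block diagonal complex symmetric matrices $H=H_1\oplus\cdots\oplus H_r$ with $\Re H>0$. It is an open convex subset of a real vector space. For $H\in\mathcal D$ put
\[
\Phi(H)=\sum_{j=1}^r\frac1{p_j}\log\det\Re H_j-\log|\det(Q+H)|.
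\]
Also let $\Pi=p_1I\oplus\cdots\oplus p_rI$, an $n\times n$ matrix.
\end{definition}

For $f_j=\exp(-\frac12x_j^TH_jx_j)$, evaluating the Gaussian integrals gives
\begin{equation}\label{eq:value}
\frac{|\Lambda(f_1,\ldots,f_r)|}{\prod_j\|f_j\|_{p_j}}
=(2\pi)^{n/2}\,e^{\Phi(H)/2}\prod_{j=1}^r\Bigl(\frac{p_j}{2\pi}\Bigr)^{n_j/(2p_j)}.
\end{equation}
The derivative of $\Phi$ in a block diagonal symmetric direction $E$ is
\[
\sum_j\tr\bigl((p_j\Re H_j)^{-1}\Re E_j\bigr)-\Re\tr\bigl((Q+H)^{-1}E\bigr).
\]
So the critical points of $\Phi$ are exactly the solutions of (\ref{eq:critical}).

\begin{lemma}\label{lem:proper}
For each $t\in\R$, the set $\{H\in\mathcal D:\Phi(H)\geq t\}$ is compact.
\end{lemma}

\begin{proof}
Write $Q+H=A+iB$ with $A,B$ real. Then $A\geq\delta I+\Re H$, and
\[
|\det(Q+H)|\geq\bigl(1+\|A^{-1/2}BA^{-1/2}\|^2\bigr)^{1/2}\det A.
\]
Hence
\[
e^{\Phi(H)}\leq\bigl(1+\|A^{-1/2}BA^{-1/2}\|^2\bigr)^{-1/2}\prod_j\prod_h\frac{h^{1/p_j}}{\delta+h},
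\]
where $h$ runs over the eigenvalues of $\Re H_j$. Since $p_j>1$, each factor $h^{1/p_j}/(\delta+h)$ is bounded, and tends to zero as $h\to0$ or $h\to\infty$. So on the given set the eigenvalues of $\Re H$ stay in a compact subset of $(0,\infty)$. The first factor then shows that $\Im H$ is bounded.
\end{proof}

\begin{lemma}\label{lem:linear}
For a complex symmetric $n\times n$ matrix $X$, the following are equivalent.
\begin{enumerate}
\item $X$ is invertible and $\Re(X^{-1})>\Pi^{-1}$.
\item $\Re(v^TXv)<(\Re v)^T\Pi(\Re v)$ for all nonzero $v\in\C^n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $v$ imaginary in (ii) shows that $\Re X>0$. So under either condition, $X$ is invertible and $R=\Re(X^{-1})$ is positive definite. Put $\alpha=\Re v$, and write $Xv=\beta+i\eta$ with $\beta,\eta$ real. We have
\[
\Re(v^TXv)+\Re\bigl((Xv)^*v\bigr)=2\alpha^T\beta,
\qquad
\Re\bigl((Xv)^*v\bigr)=\beta^TR\beta+\eta^TR\eta.
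\]
Therefore
\[
\alpha^T\Pi\alpha-\Re(v^TXv)=\alpha^T\Pi\alpha-2\alpha^T\beta+\beta^TR\beta+\eta^TR\eta.
\]
If $R>\Pi^{-1}$ and $v\neq0$, the right side exceeds $|\Pi^{1/2}\alpha-\Pi^{-1/2}\beta|^2$. This gives (ii). Conversely, assume (ii), and take $v=X^{-1}\beta$ with $\beta$ real. Then $\eta=0$ and $\alpha=R\beta$, so $R\Pi R>R$. Thus $\Pi>R^{-1}$, and (i) follows.
\end{proof}

\begin{lemma}\label{lem:hessian}
At every critical point of $\Phi$, the Hessian is negative definite.
\end{lemma}

\begin{proof}
Let $H$ be a critical point. A real block diagonal change of variables alters $\Phi$ by a constant, so we may assume that $\Re H=\Pi^{-1}$. Put $X=(Q+H)^{-1}$. Then $X_{jj}=I$ by (\ref{eq:critical}), and $\Re(X^{-1})>\Pi^{-1}$. Define
\[
U=2\Pi^{-1/2}X\Pi^{-1/2}-I.
\]
By Lemma~\ref{lem:linear}, we have $\Re(v^TUv)<|v|^2$ for all $v\neq0$. Since $U$ is symmetric, the Takagi factorization \cite[Section~4.4]{HJ} gives $\|U\|<1$. The diagonal blocks of $U$ are $d_jI$, where $d_j=2/p_j-1\geq0$.

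Let $E\neq0$ be block diagonal and symmetric, and put $F=\frac12\Pi E$. The second derivative of $\Phi$ in the direction $E$ is
\[
\Re\tr(XEXE)-\sum_jp_j\tr\bigl((\Re E_j)^2\bigr).
\]
In terms of $U$ and $F$,
\begin{align*}
\tr(XEXE)&=\tr(UFUF)+\sum_j(1+2d_j)\tr(F_j^2),\\
p_j\tr\bigl((\Re E_j)^2\bigr)&=(1+d_j)\bigl(\|F_j\|_{\rm HS}^2+\Re\tr(F_j^2)\bigr).
\end{align*}
So the second derivative equals
\[
\Re\tr(UFUF)-\|F\|_{\rm HS}^2-\sum_jd_j\bigl(\|F_j\|_{\rm HS}^2-\Re\tr(F_j^2)\bigr).
\]
This is at most $(\|U\|^2-1)\|F\|_{\rm HS}^2$, which is negative.
\end{proof}

\begin{proposition}\label{prop:unique}
The function $\Phi$ has exactly one critical point.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:proper}, the upward gradient flow of $\Phi$ exists for all positive time, and each trajectory accumulates at a critical point. By Lemma~\ref{lem:hessian}, each critical point attracts a neighborhood of itself. So the basins of attraction of the critical points are nonempty, open and disjoint, and they cover $\mathcal D$. Since $\mathcal D$ is connected, there is exactly one basin.
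\end{proof}

\section{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
First let $G(x)=\exp(-\frac12x^TQx)$. A maximizer exists by Lemma~\ref{lem:exist}, and every maximizer consists of centered Gaussians by Proposition~\ref{prop:gaussian}. By (\ref{eq:value}), the corresponding matrix $H$ maximizes $\Phi$. So it is the unique critical point given by Proposition~\ref{prop:unique}. This proves (i) and (ii) for such $G$.

Now let $G(x)=c\exp(-\frac12x^TQx+h^Tx)$. For $y,\eta\in\R^n$, the maps $f_j\mapsto e^{i\eta_j^Tx_j}f_j(x_j-y_j)$ are isometries of $L^{p_j}$ that preserve the set of Gaussians. They have the effect of changing $c$ and replacing $h$ by $h-Qy+i\eta$. Since $\Re Q$ is invertible, we can choose $y,\eta$ so that this vector is zero. Part (i) now follows from the first case.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:BL}]
Let $\Gamma(f_1,\ldots,f_r)$ denote the integral in (\ref{eq:BL}). Let $C_0$ be the supremum of (\ref{eq:BL}) over centered Gaussians. We may assume that $C_0$ is finite. For $0<\eps\leq1$, let $S_\eps$ be the integral operator on $\R^d$ with kernel
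\[
k_\eps(y,y')=(2\pi\eps)^{-d/2}\exp\Bigl(-\frac\eps2|y|^2-\frac{|y-y'|^2}{2\eps}-\frac\eps2|y'|^2\Bigr).
\]
It is a contraction on every $L^p$, and it maps centered Gaussians to centered Gaussians. The form $\Gamma(S_\eps f_1,\ldots,S_\eps f_r)$ is of type (\ref{eq:form}), with kernel
\[
G_\eps(y)=\int_{\R^m}e^{-\frac12x^TQx}\prod_jk_\eps(B_jx,y_j)\,dx.
\]
The matrix $\Re Q+\eps\sum_jB_j^TB_j$ is positive definite. So $G_\eps$ is a nonzero multiple of the exponential of a quadratic form, and $|G_\eps(y)|$ is at most a constant times $e^{-\eps|y|^2/2}$. Thus $G_\eps$ is a centered Gaussian.

Assume first that all $p_j>1$. By Theorem~\ref{thm:main}, the kernel $G_\eps$ has a maximizer $(h_1,\ldots,h_r)$ consisting of centered Gaussians. We have
\[
|\Gamma(S_\eps h_1,\ldots,S_\eps h_r)|\leq C_0\prod_j\|S_\eps h_j\|_{p_j}\leq C_0\prod_j\|h_j\|_{p_j}.
\]
So $C(G_\eps)\leq C_0$. That is, for all Schwartz functions $f_j$,
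\begin{equation}\label{eq:eps}
|\Gamma(S_\eps f_1,\ldots,S_\eps f_r)|\leq C_0\prod_j\|f_j\|_{p_j}.
\end{equation}
If some exponents equal $1$, replace them by $p\in(1,2]$, and let $q=p/(p-1)$. For these indices use the estimate $\|S_\eps h_j\|_1\leq\|e^{-\eps|y|^2/2}\|_q\|h_j\|_p$ in the argument above. The factor $\|e^{-\eps|y|^2/2}\|_q$ tends to $1$ as $p\to1$. So (\ref{eq:eps}) holds in this case as well.

Finally, let $\eps\to0$. Then $S_\eps f_j\to f_j$ pointwise. For each $N$ we have $|S_\eps f_j(y)|=O((1+|y|)^{-N})$, uniformly in $\eps$. By the assumption on the kernels of $\Re Q,B_1,\ldots,B_r$, the integrand is $O((1+|x|)^{-N})$, uniformly in $\eps$. Dominated convergence in (\ref{eq:eps}) completes the proof.
\end{proof}

\section{Some consequences}

In this section we assume that $1<p_j\leq2$ for all $j$, except in Note~\ref{note:sharp}. We first recover the tensorization property, which in Lieb's approach is the starting point.

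\begin{corollary}\label{cor:tensor}
Let $G$ and $G'$ be Gaussians on $\prod_j\R^{n_j}$ and $\prod_j\R^{n_j'}$. Regard $G\otimes G'$ as a Gaussian on $\prod_j\R^{n_j+n_j'}$. Then $C(G\otimes G')=C(G)\,C(G')$.
\end{corollary}

\begin{proof}
As in the proof of Theorem~\ref{thm:main}, we may assume that $G,G'$ are centered. If $H$ and $H'$ solve (\ref{eq:critical}) for $G$ and $G'$, then the matrices $H_j\oplus H_j'$ solve it for $G\otimes G'$. Apply Theorem~\ref{thm:main}(ii).
\end{proof}

Our second consequence is a H\"older inequality for complex covariances. Let $X$ be a complex symmetric $n\times n$ matrix. Let $\omega_X$ be the linear functional on polynomials in $x$ that is defined by the formal identity $\omega_X(e^{v^Tx})=e^{v^TXv/2}$. Let $\gamma$ denote standard Gaussian measure.

\begin{corollary}\label{cor:holder}
Assume that $X_{jj}=I$ for all $j$. Then the following are equivalent.
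\begin{enumerate}
\item For all complex polynomials $\phi_1,\ldots,\phi_r$,
\[
\bigl|\omega_X\bigl(\phi_1(x_1)\cdots\phi_r(x_r)\bigr)\bigr|\leq\prod_j\|\phi_j\|_{L^{p_j}(\gamma)}.
\]
\item $\Re(v^TXv)\leq\sum_jp_j|\Re v_j|^2$ for all $v\in\C^n$.
\end{enumerate}
\end{corollary}

\begin{proof}
To get (ii) from (i), take $\phi_j=1+\eps v_j^Tx_j$ and expand as in Proposition~\ref{prop:second}.

Now assume (ii). For $0<\eps<1$, the matrix $(1-\eps)X+\eps I$ satisfies (ii) strictly for $v\neq0$, because $p_j>1$. By continuity we may therefore assume that $X$ itself does so. By Lemma~\ref{lem:linear}, the matrix $Q=X^{-1}-\Pi^{-1}$ has positive definite real part. The matrix $H=\Pi^{-1}$ solves (\ref{eq:critical}). So by Theorem~\ref{thm:main}, the functions $f_j=e^{-|x_j|^2/(2p_j)}$ form a maximizer for $G=e^{-x^TQx/2}$. We have
\[
\frac{\Lambda(\phi_1f_1,\ldots,\phi_rf_r)}{\Lambda(f_1,\ldots,f_r)}=\omega_X(\phi_1\cdots\phi_r),
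\qquad
\frac{\|\phi_jf_j\|_{p_j}}{\|f_j\|_{p_j}}=\|\phi_j\|_{L^{p_j}(\gamma)}.
\]
This gives (i).
\end{proof}

For $r=2$ and $X_{12}$ a scalar matrix, Corollary~\ref{cor:holder} is complex hypercontractivity from $L^p$ to $L^q$ with $p\leq2\leq q$ \cite{Weissler}. For real $X$ it is a case of \cite{CDP}.

\begin{note}\label{note:sharp}
Corollary~\ref{cor:holder} fails when $r=2$ and $p_1=p_2=p>2$. Take $n_1=n_2=1$ and $X_{12}=i\sqrt{p-1}$. Then (ii) holds. For $\phi_j=1+i\eps(x_j^2-1)$, the left side of (i) is $1+2(p-1)\eps^2$, while the right side is $1+2\eps^2+O(\eps^4)$. For $r=2$, Lieb's theorem does allow certain exponents above $2$. We make no claim about Problem~\ref{prob} for such exponents.
\end{note}

We close with the case $p_1=\cdots=p_r=2$. A pure Gaussian state of $n$ bosonic modes is a normalized Gaussian $\Psi$ on $\R^n$. Suppose that party $j$ holds $n_j$ of the modes. The {\it geometric entanglement} of $\Psi$ is $-\log\max|\langle\Psi,\psi_1\otimes\cdots\otimes\psi_r\rangle|^2$, the maximum being over unit vectors $\psi_j$ \cite{WG}. It has been computed using Gaussian trial states, for instance in \cite{BR}. When $\Psi$ is real, the restriction to Gaussians is justified by \cite{Lieb}. It is in fact always justified.

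\begin{corollary}
Every multipartite pure bosonic Gaussian state has a unique closest product state up to phase, and this product state is Gaussian. The geometric entanglement is additive on pure bosonic Gaussian states.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} and Corollary~\ref{cor:tensor} with $G=\overline\Psi$.
\end{proof}

\section{Appendix}

We illustrate the main theorems by finding the best constant in Young's inequality for twisted convolution, for exponents in $(1,2]$. Identify $\C^d$ with $\R^{2d}$. Let $1<p_1,p_2,p_3\leq2$, and assume that $\theta=\sum_j1/p_j$ is at most $2$. Put
\[
t_0=1-\frac\theta2,\qquad t_j=\frac\theta2-\frac1{p_j}\quad(j=1,2,3).
\]
Then $t_0\geq0$, the numbers $t_1,t_2,t_3$ are positive, and $t_0+t_1+t_2+t_3=1$. We use the convention $0^0=1$.

\begin{proposition}
For Schwartz functions $f_1,f_2,f_3$ on $\C^d$,
\[
\Bigl|\iint f_1(x)f_2(y)f_3(x+y)\,e^{i\Im(x^*y)}\,dx\,dy\Bigr|\leq A^d\prod_{j=1}^3\|f_j\|_{p_j},
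\qquad
A=(2\pi)^{2-\theta}\prod_{j=1}^3p_j^{1/p_j}\prod_{l=0}^3t_l^{t_l}.
\]
The constant $A^d$ is best possible.
\end{proposition}

\begin{proof}
Consider the kernel $G_\eps$ from the proof of Theorem~\ref{thm:BL}. It is unchanged when one unitary map of $\C^d$ is applied to all three variables. It is replaced by $\overline{G_\eps}$ when all three variables are conjugated. By the uniqueness in Theorem~\ref{thm:main}, its maximizer consists, up to scalars, of real radial Gaussians. The operator $S_\eps$ preserves this class. So that proof shows that the best constant is the supremum over the functions $f_j=e^{-s_j|x|^2/2}$ with $s_j>0$.

For these functions the integral equals $(2\pi)^{2d}(1+s_2s_3+s_3s_1+s_1s_2)^{-d}$, and $\|f_j\|_{p_j}=(2\pi/(p_js_j))^{d/p_j}$. The weighted inequality of arithmetic and geometric means gives
\[
\frac{s_1^{1/p_1}s_2^{1/p_2}s_3^{1/p_3}}{1+s_2s_3+s_3s_1+s_1s_2}\leq\prod_{l=0}^3t_l^{t_l}.
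\]
If $t_0>0$, equality holds when $(1,s_2s_3,s_3s_1,s_1s_2)$ is proportional to $(t_0,t_1,t_2,t_3)$. If $t_0=0$, equality is approached when $(s_2s_3,s_3s_1,s_1s_2)$ is a large multiple of $(t_1,t_2,t_3)$.
\end{proof}

For $\theta=2$ this is the constant in the sharp Young inequality on $\R^{2d}$ \cite{Beckner,BL}, so the phase plays no role; compare \cite{KR}. For $\theta<2$ the inequality is false without the phase.

\end{document}
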